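\documentclass{amsart}

\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\LL{{\mathbb L}}
\def\UU{{\mathbb U}}
\def\Ql{{\Q_\ell}}
\def\Gm{{\mathbb G_m}}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\M{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}

\def\fa{{\mathfrak a}}
\def\fc{{\mathfrak c}}
\def\fe{{\mathfrak e}}
\def\g{{\mathfrak g}}
\def\fl{{\mathfrak l}}
\def\fm{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\ft{{\mathfrak t}}

\def\G{\Gamma}
\def\w{\omega}
\def\kbar{{\overline{k}}}
\def\cGhat{\widehat{\cG}}
\def\Ghat{\widehat{G}}
\def\Hnab{H_{\mathrm{nab}}}
\def\tp{\mathrm{top}}

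\newcommand\ad{\operatorname{ad}}
\newcommand\id{\operatorname{id}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Der{\operatorname{Der}}
\newcommand\End{\operatorname{End}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\coker{\operatorname{coker}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Unipotent Sections of Curves with Two Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\section{Introduction}

Suppose that $C$ is a smooth, projective, geometrically connected curve of genus
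$g\ge 2$ over a field $K$ of characteristic zero. Its \'etale fundamental group
is an extension of the absolute Galois group $G_K$ by the geometric fundamental
group $\pi$. Replacing $\pi$ by its $\ell$-adic prounipotent completion $\cP$
gives an extension
$$
1 \to \cP(\Ql) \to \widetilde G \to G_K \to 1.
$$
Write $\Hnab^1(G_K,\cP)$ for the set of its continuous sections modulo
conjugation by $\cP(\Ql)$. A rational point $x$ determines an element $s_x$ of
this set. The unipotent form of Grothendieck's Section Conjecture asks whether
$x\mapsto s_x$ is a bijection. Hain \cite[Thm.~3]{hain} proved that it is when
$g\ge 5$ and $C$ is the generic curve over $K=k(\M_{g,n}[m])$, provided that the
$\ell$-adic cyclotomic character of $k$ has infinite image and that
$H^1(G_k,\Ql(r))$ is finite dimensional for all $r>1$.

In this paper we remove the hypotheses on $g$ and $k$, and we replace the
generic curve by any curve that depends on two parameters. If $K$ is finitely
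generated over $k$, the {\em number of moduli} of $C$ is the dimension of the
closure of its moduli point in $\M_{g/k}$. It equals the rank of the
Kodaira--Spencer map $\Der_k K \to H^1(C,T_C)$.

\begin{bigtheorem}
\label{thm:main}
Suppose that $k$ is a field of characteristic zero, that $K$ is finitely
generated over $k$, and that $C/K$ is a curve of genus $g\ge 2$ with at least
two moduli. Then for every prime number $\ell$ the map
$$
C(K) \to \Hnab^1(G_K,\cP)
$$
is a bijection.
\end{bigtheorem}

For example, if $g\ge 3$, the generic curve over $k(\M_{g,n}[m])$ has exactly
$n$ classes of unipotent sections for every $k$, since it has $n$ rational
points \cite{earle-kra,hain}. The theorem applies equally to all finitely
generated extensions of this field, and to all subvarieties of $\M_g[3]$ of
dimension $\ge 2$, however special. Nothing is assumed about monodromy. The
unipotent statement for this class of curves implies the pro-$\ell$ and
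profinite ones (Corollary~\ref{cor:profinite}). The usual method of passing to
finite coverings is not available for unipotent sections, as they need not come
from sections of $\pi_1(C)\to G_K$.

Our second result bounds the amount of the fundamental group that is needed. Let
$\cP_r$ be the largest $r$-step nilpotent quotient of $\cP$. Sections of the
corresponding extension are said to have {\em depth} $r$.

\begin{bigtheorem}
\label{thm:depth}
There are integers $r_0(g)$ and $N(g,r)\ge r$ such that, for all $k$, $K$, $C$
and $\ell$ as in Theorem~\ref{thm:main} and all $r\ge 1$:
\begin{enumerate}
\item a class in $\Hnab^1(G_K,\cP_r)$ comes from a point of $C(K)$ if and only
if it lifts to depth $N(g,r)$;
\item if $r\ge r_0(g)$, this point is unique.
\end{enumerate}
\end{bigtheorem}

In particular, the absence of rational points is always explained by a nilpotent
obstruction whose depth is bounded in terms of the genus alone. These phenomena
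are topological, and over a complete base the quadratic obstruction is already
enough.

\begin{bigtheorem}
\label{thm:top}
Suppose that $C\to T$ is a family of curves of genus $g\ge 2$ with at least two
moduli over a smooth connected complex variety. Then Theorems~\ref{thm:main} and
\ref{thm:depth} hold with $G_K$, $\Ql$ and $C(K)$ replaced by $\pi_1^\tp(T)$,
$\C$ and $C(T)$. If $T$ is projective, then $C(T)$ maps bijectively to the set
of classes of depth $1$ that lift to depth $2$.
\end{bigtheorem}

The bound on the number of moduli is optimal, even if one keeps Hain's
hypotheses on $k$. These are satisfied by the fields in the next statement.

\begin{bigtheorem}
\label{thm:sharp}
For each $g\ge 3$ and each $\ell$, there are a finite extension $k$ of $\Q_p$,
where $p\neq\ell$, and a curve $C/K$ of genus $g$ with one modulus over $k$, for
which $C(K)$ is finite and $\Hnab^1(G_K,\cP)$ is uncountable.
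\end{bigtheorem}

We do not settle the case of one modulus when $K$ is finitely generated over
$\Q$. Nor do we obtain a numerical value for $N(g,r)$, whose existence comes
from a compactness argument.

The closest earlier work is that of Luo and Watanabe \cite{lw}. For $k$ finitely
generated over $\Q$, they extend Hain's classification of unipotent sections
over $\M_{g,n/k}$ to $g\ge 3$, and deduce the pro-$\ell$ and profinite section
conjectures for generic pointed curves. Their results also cover level
structures, and bases that have the geometric fundamental group of a level
covering. Li, Litt, Salter and Srinivasan \cite{llss} had shown that the generic
unpointed curve of genus $\ge 3$ has no profinite sections. These arguments,
like Hain's, use detailed knowledge of mapping class groups. The recent results
of \cite{lw2} and the announced proof \cite{openai} of the $p$-adic section
conjecture concern profinite or pro-$2$ sections and are not used here. The idea
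of finding rational points by nilpotent obstructions is due to Ellenberg
\cite{ellenberg} and Kim \cite{kim}.

The proof has a local part and a global part. Each derivation of the base field
acts on the Hodge graded de Rham fundamental Lie algebra of $C$ by an outer
derivation. We show that commuting lifts of two such outer derivations, of Hodge
degree $-1$, single out a point of $C$. The reason is that a certain Koszul
complex on $C$ has cohomology in degree $2$. Since $C$ has dimension $1$, the
complex must fail to be exact at some point. It follows that every flat,
Griffiths transversal connection on a torsor under the de Rham fundamental group
comes from a point (Theorem~\ref{thm:flat}). In the global part, we use the
Hodge grading of the monodromy Lie algebra to degenerate an arbitrary section to
a Griffiths transversal one, and we show that the degeneration is trivial.

Several ingredients have well known models. Green \cite{green} and Nori
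\cite{nori} control cohomology over a base by Koszul complexes of Higgs fields.
Mochizuki \cite{mochizuki} recovers a point of a curve from the effect of a
section on differentials. The degeneration is a unipotent analogue of Simpson's
$\C^\ast$-action \cite{simpson}, and the last assertion of Theorem~\ref{thm:top}
uses a weight argument in the spirit of Goldman and Millson \cite{gm}.

\bigskip

\noindent{\em Convention:} Curves, and the fibers of families of curves, are
smooth, projective and geometrically connected. Duals and cochains of
pronilpotent Lie algebras are continuous. A {\em variation} is a graded
polarizable, admissible variation of $\Q$-mixed Hodge structure (MHS). We regard
its de Rham realization as a filtered algebraic vector bundle with regular
connection \cite{deligne:ode}.

\section{Sections and Unipotent Completions}

A family $C\to T$ of curves of genus $g\ge 2$ gives an extension
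$$
1\to \pi \to \pi_1(C) \to \G \to 1,\qquad \G=\pi_1(T),
$$
of topological or of \'etale fundamental groups \cite[Lem.~4.1]{hain}. The
coefficient field $E$ is $\C$ in the first case and $\Ql$ in the second. Denote
the Lie algebra of $\cP$ by $\p$. Its weight filtration is its lower central
series. Set $\p_r=\p/W_{-r-1}\p$ and $H=\p_1$. A section of depth $r$ is a
section of the pushout extension
$$
\big(\cP_r(E)\rtimes \pi_1(C)\big)/\pi \to \G,
$$
which is required to be continuous in the \'etale case. If the family has a
section $b$, then $\G$ acts on $\cP_r$, and sections of depth $r$ are cocycles
$\G\to\cP_r(E)$. Their classes correspond to $\G$-equivariant torsors, and $s_x$
corresponds to the torsor $\cP_{b,x}$ of unipotent paths from $b$ to $x$.

We will use three standard facts. First, two sections of depth $r$ that become
conjugate over an extension of the coefficient field are already conjugate,
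because their transporter is a torsor under a unipotent group. Second, if $T$ is
smooth, every rational section of $C\to T$ is regular \cite[Rem.~3.3]{hain}.
Third, a non-isotrivial family has only finitely many sections, by the theorem
of Manin and Grauert \cite{grauert}.

By Labute's theorem \cite{labute},
$$
\Gr^W_\bullet\p \cong \LL(H)/\big(\textstyle\sum_i [a_i,b_i]\big),
$$
where $\LL(H)$ is the free Lie algebra and $a_1,b_1,\dots,a_g,b_g$ is any
symplectic basis of $H$.

\begin{lemma}
\label{lem:commute}
Two commuting homogeneous elements of $\Gr^W_\bullet\p$ are linearly dependent.
So are two commuting elements of $\p$.
\end{lemma}

\begin{proof}
As $2g>2$, two homogeneous elements lie in the kernel of a non-zero character.
We may take it to be the coefficient of $a_1$. Its kernel in $\LL(H)$ is freely
generated by the $\ad_{a_1}^j z$, where $j\ge 0$ and $z\neq a_1$ is a basis
element. The relations $\ad_{a_1}^j\sum_i[a_i,b_i]$ eliminate the generators
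$\ad_{a_1}^{j+1}b_1$. So the kernel in $\Gr^W_\bullet\p$ is free, which proves
the first assertion. Given two independent elements of $\p$, we can make their
leading terms independent by subtracting a multiple of one from the other. The
second assertion follows.
\end{proof}

\section{The de Rham Fundamental Group}

\subsection{The universal connection form}

Let $S=\M_{g,1/\C}[3]$, let $\cX\to S$ be the universal curve, and let $b$ be
its tautological section. The Lie algebras $\p_r$ of the fibers, based at $b$,
form variations over $S$ with $F^1\p_r=0$ and $F^{-r}\p_r=\p_r$. The coordinate
rings of the torsors $\cP_{b,x}$ form a direct limit $\cB$ of variations over
$\cX$, with $F^0\cB=\cB$. All structure maps are morphisms of variations. See
\cite{hain:dht,hain-zucker}. Admissibility also follows from Beilinson's
description of these local systems as relative cohomology groups
\cite[Prop.~3.4]{dg}.

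Set $\cY=\Spec_\cX(\cB/F^1\cB)$. This is a reduction of the path torsor to the
group $F^0\cP=\exp F^0\p$. It is the inverse limit of $F^0\cP_r$-torsors
$\cY_r\to\cX$. Over $\cY$ the path torsor has a tautological trivialization,
which respects Hodge filtrations. In it, the connection takes the form
$\nabla+\w$, where $\nabla$ is the Gauss--Manin connection of $\p$ and $\w$ is a
$\p$-valued $1$-form on $\cY$. The image of $\w$ in $\p_r$ is defined on
$\cY_r$.

Since $\w$ is a connection form, it identifies the tangent spaces of the fibers
of $\cY\to\cX$ with $F^0\p$, and $F^0\cP$ acts on $\nabla+\w$ by conjugation.
Griffiths transversality says that $\w$ takes values in $F^{-1}\p$. Flatness
says that
\begin{equation}
\label{eqn:mc}
\nabla\w+\tfrac12[\w,\w]=0.
\end{equation}

\subsection{Curves over differential fields}

\begin{definition}
A {\em differential curve} of genus $g$ consists of a field $L\supseteq\C$, a
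set $\Delta$ of commuting $\C$-linear derivations of $L$, and a point of $S(L)$.
We denote the pullbacks of $\cX$, $\cY$ and the de Rham bundle $\p$ to $L$ by
$X$, $Y$ and $\p$. The {\em rank} of the differential curve is the dimension of
the subspace of $H^1(X,T_X)$ spanned by the Kodaira--Spencer classes of the
elements of $\Delta$.
\end{definition}

A {\em form} is a family $\alpha=(\alpha_\partial)_{\partial\in\Delta}$ of
elements of $\p$. It is {\em flat} if
$$
\nabla_\partial\alpha_{\partial'}-\nabla_{\partial'}\alpha_\partial
+[\alpha_\partial,\alpha_{\partial'}]=0
\qquad\text{for all }\partial,\partial'\in\Delta.
$$
A point $y\in Y(L)$ is a $\C$-morphism $\Spec L\to\cY$. It therefore gives a
flat form $y^\ast\w$ with values in $F^{-1}\p$, and a flat connection
$\nabla^y=\nabla+\ad y^\ast\w$ on $\p$. A form $\alpha$ is {\em
$\nabla^y$-closed} if
$\nabla^y_\partial\alpha_{\partial'}=\nabla^y_{\partial'}\alpha_\partial$ for
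all $\partial,\partial'$. It is {\em exact} if $\alpha=\nabla^y u$ for some
$u\in\p$. We use the same terms for $\p_r$.

\subsection{The Higgs field}
\label{sec:higgs}

Set $\p^j=\Gr_F^j\p$ and $\n=\prod_{j<0}\p^j$. The operators $\nabla_\partial$
induce commuting $L$-linear derivations $\theta_\partial$ of degree $-1$ of
$\Gr_F\p=\prod_{j\le 0}\p^j$.

Choose $\partial_1,\dots,\partial_\nu\in\Delta$ with linearly independent
Kodaira--Spencer classes, and let $V$ be their span over $L$. The derivations of
$\cO_X$ whose restriction to $L$ lies in $V\otimes\cO_X$ form a vector bundle
$\cT$. It is an extension
\begin{equation}
\label{eqn:ks}
0\to T_X\to\cT\to V\otimes\cO_X\to 0
\end{equation}
whose connecting homomorphism is the Kodaira--Spencer map. Denote the pullback
of $\cT^\ast$ to $Y$ by $\cF$.

Let $\fe=\n\rtimes V$ be the graded Lie algebra in which $\partial_i$ has degree
$-1$ and acts on $\n$ as $\theta_{\partial_i}$. As an element of $\fe$, we
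denote $\partial_i$ by $\theta_i$. The group $F^0\cP$ and its Lie algebra $\p^0$
act on $\fe$, which is an ideal of $\Gr_F\p\rtimes V$. The part of $\nabla+\w$
of degree $-1$ is an $F^0\cP$-equivariant section $\Theta$ of $\cF$ with
coefficients in $\fe^{-1}=\p^{-1}\oplus V$. It satisfies $[\Theta,\Theta]=0$ by
(\ref{eqn:mc}).

If $y$ is a point of $Y$ over the point $x$ of $X$, then
$\Theta_y:\cT_x\to\fe^{-1}$ is injective. Indeed, it induces the identity of
$V$, and the composite $T_xX\to\p^{-1}\to\p_1^{-1}=H^0(X,\Omega^1_X)^\ast$ is
dual to the evaluation of differentials at $x$. Set
$$
\ft_y=\Theta_y(\cT_x) \quad\text{and}\quad \fl_y=\Theta_y(T_xX).
$$
These are abelian subalgebras of $\fe$.

If $Z$ is a representation of the prounipotent group $\exp\fe$, the action of
$\Theta$ makes
$$
\cK(Z)=Z\otimes\Lambda^\bullet\cF
$$
a complex of $\cO_Y$-modules. Evaluating cochains on $\Theta$ gives a chain map
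from $C^\bullet(\fe,Z)$ to the complex of its global sections. If $Z$ is graded,
we assign {\em total degree} $i+q$ to $Z^i\otimes\Lambda^q\cF$. The differential
and the chain map preserve total degree.

\begin{proposition}
\label{prop:comparison}
This chain map induces an isomorphism
$H^\bullet(\fe,Z)\cong\mathbb H^\bullet(Y,\cK(Z))$.
\end{proposition}

\begin{proof}
First suppose that $V=0$ and $Z=\cO(\exp\n)$. The left side is $L$, in degree
$0$. The spectrum of $\Gr_F\cB$ is the torsor under $\exp\n\rtimes F^0\cP$
induced from $Y$, which is $Y\times\exp\n$. This identifies the direct image of
$\cK(Z)$ on $X$ with $\Gr_F$ of the relative de Rham complex of $\cB$.

On a complex fiber, the Hodge--de Rham spectral sequence of each $W_n\cB$
degenerates \cite{sz}. So the hypercohomology groups of its graded de Rham
complex have constant dimension on $S$. They form vector bundles whose formation
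commutes with base change. It therefore suffices to show that
$H^\bullet(\pi,\cO(\cP))=\C$. This is clear in degree $0$. The group $H^1$
vanishes because unipotent representations of $\pi$ are closed under extensions.
By Poincar\'e duality, $H^2$ is the space of coinvariants of $\cO(\cP)$. It
vanishes because a non-zero element of $\p$ acts surjectively on $\cO(\cP)$.

Every representation of $\exp\n$ has a right resolution by direct sums of copies
of $\cO(\exp\n)$. This proves the result when $V=0$. In general, filter both
complexes by the powers of the ideal generated by $V^\ast$. The map on graded
quotients is the tensor product of $\Lambda^\bullet V^\ast$ with the map for
$V=0$.
\end{proof}

Taking $Z=L$ and total degrees $0$ and $1$, we obtain:

\begin{corollary}
\label{cor:Y}
One has $H^0(Y,\cO_Y)=L$ and $H^1(Y,\cO_Y)=0$. The space $R:=H^0(Y,\cF)$ is the
dual of $\fe^{-1}$, and it generates $\cF$.
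\end{corollary}

\section{Commuting Higgs Fields}

In this section $\nu$ is $1$ or $2$. Since $Y$ is affine over $X$,
quasi-coherent sheaves on $Y$ have no cohomology in degrees $\ge 2$. So, by
Corollary~\ref{cor:Y}, a sheaf that is generated by its global sections has no
$H^1$. Call a quasi-coherent sheaf on $Y$ {\em vertical} if it vanishes over a
non-empty open subset of $X$. A vertical sheaf has no $H^1$, and $H^0$ is exact
and faithful on vertical sheaves.

\subsection{Base loci}

\begin{lemma}
\label{lem:ample}
The vector bundle $\cT^\ast$ is ample.
\end{lemma}

\begin{proof}
We may extend scalars to an algebraic closure of $L$. By Hartshorne's criterion
\cite{hartshorne}, it suffices to show that $\cT^\ast$ has no non-zero
semistable quotient of slope $\le 0$. Such a quotient receives no non-zero map
from $\Omega^1_X$. It therefore receives a non-zero map from
$V^\ast\otimes\cO_X$, and so has slope $0$. The cokernel of this map is
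semistable of slope $0$ and is a quotient of $\Omega^1_X$, so it vanishes. Our
quotient is thus a trivial bundle, and $H^0(X,\cT)\neq 0$. This is impossible,
as the connecting homomorphism of (\ref{eqn:ks}) is injective.
\end{proof}

We also need first order deformations. Let $L'$ be either $L$ or
$L[\epsilon]/(\epsilon^2)$. Until the end of the proof of
Proposition~\ref{prop:planes}, all objects are extended to $L'$ without change
of notation. Suppose that $\fa$ is a graded direct summand of $\fe$ that is free
of finite rank over $L'$. Let $M\subseteq R$ be the annihilator of $\fa^{-1}$
and set
$$
\cQ=\coker\{M\otimes\cO_Y\to\cF\}.
$$

\begin{lemma}
\label{lem:vertical}
The map $(\fa^{-1})^\ast=R/M\to H^0(Y,\cQ)$ is surjective, and $\cQ$ is
vertical.
\end{lemma}

\begin{proof}
The first assertion holds because the image of $M\otimes\cO_Y$ has no $H^1$. For
the second we may reduce modulo $\epsilon$, and so assume that $L'=L$.

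Let $\cR$ be the kernel of $R\otimes\cO_Y\to\cF$. Corollary~\ref{cor:Y} gives
$H^1(\cR)=0$. The sheaf $\cR\otimes\cF^{\otimes j}$ is a quotient of a sum of
copies of $\cR$, so it has no $H^1$ either. By induction,
$R^{\otimes j}\to H^0(\cF^{\otimes j})$ is surjective for all $j$. So is
$\Sym^jR\to H^0(\Sym^j\cF)$. The image of $H^0(\Sym^j\cF)$ in $H^0(\Sym^j\cQ)$
is therefore a quotient of $\Sym^j(R/M)$, and is finite dimensional.

Now regard these sheaves as sheaves on $X$. The direct image $\cA$ of $\cO_Y$ is
a union of iterated extensions of $\cO_X$. By Lemma~\ref{lem:ample}, we can
choose $j>0$ so that $\Sym^j\cT^\ast$ is globally generated and has no $H^1$.
Then $\cA\otimes\Sym^j\cT^\ast$ is globally generated as an $\cO_X$-module. It
follows that $\Sym^j\cQ$ is a coherent $\cO_X$-module.

Suppose that its rank $\rho$ is positive. The algebra $\cA$ acts on its torsion
free quotient. The trace of this action, divided by $\rho$, is a retraction
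$\cA\to\cO_X$. This is impossible, as $H^1(\cA)=0$ and $H^1(\cO_X)\neq 0$. So
$\Sym^j\cQ$ is vertical. Since $\cQ$ is finitely generated over $\cO_Y$,
Nakayama's Lemma shows that $\cQ$ is vertical.
\end{proof}

\begin{corollary}
\label{cor:jets}
If $y\in Y(L')$ has ideal sheaf $\fm$, then the elements of $R$ that vanish at
$y$ generate $\fm\cF$.
\end{corollary}

\begin{proof}
Take $\fa=\ft_y$. The composite
$\ft_y^\ast\to H^0(\cQ)\to H^0(\cF/\fm\cF)$ is bijective and the first map is
surjective. So the second is bijective. As both sheaves are vertical,
$\cQ=\cF/\fm\cF$.
\end{proof}

\subsection{Abelian subalgebras}

Suppose now that $\fa$ is abelian. Let $Z$ be the coordinate ring of
$\exp\fe/\exp\fa$. It is a graded polynomial algebra on $(\fe/\fa)^\ast$, with
$Z^1=M$. Denote the cohomology sheaves of $\cK(Z)$ by $\cH^q$.

\begin{lemma}
\label{lem:koszul}
If $q\ge 1$, then $\cH^q$ vanishes on every open set on which $\cQ$ vanishes,
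and there is a graded surjection $\Lambda^q\fa^\ast\to H^0(Y,\cH^q)$. It is an
isomorphism when $q\ge 2$.
\end{lemma}

\begin{proof}
Filter the differential algebra $\cK(Z)$ by the powers of its ideal of elements
of positive total degree. The filtration is finite in each total degree. The
associated graded complex is $\Sym(\fe/\fa)^\ast\otimes\Lambda^\bullet\cF$. Up
to sign, its differential is the derivation that extends
$$
(\fe/\fa)^\ast\otimes\cO_Y\to M\otimes\cO_Y\to\cF.
$$
Where $\cQ$ vanishes, this map is a locally split surjection. There the graded
complex is locally the tensor product of a symmetric algebra with the polynomial
de Rham complex $\Sym\cF\otimes\Lambda^\bullet\cF$. It is exact in positive
degrees by the Poincar\'e Lemma. This proves the first assertion, and shows that
$\cH^q$ is vertical when $q\ge 1$.

By Proposition~\ref{prop:comparison} and Shapiro's Lemma, the hypercohomology of
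$\cK(Z)$ is $H^\bullet(\fa)=\Lambda^\bullet\fa^\ast$. The remaining assertions
follow from the exact sequences
$$
0\to H^1(Y,\cH^{q-1})\to\Lambda^q\fa^\ast\to H^0(Y,\cH^q)\to 0.
$$
\end{proof}

The next result is the source of all rational points in this paper.

\begin{proposition}
\label{prop:planes}
If $\fa\subseteq\fe^{-1}$ is an abelian direct summand of rank $2$, then there
is a unique $y\in Y(L')$ such that $\fa\subseteq\ft_y$.
\end{proposition}

\begin{proof}
The part of $\cH^2$ of total degree $2$ is the cokernel of
$M\otimes\cF\to\Lambda^2\cF$, which is $\Lambda^2\cQ$. Choose an affine open
subset of $X$ over which $\cQ$ is supported. Let $B$ be the coordinate ring of
its inverse image in $Y$, and set $Q=H^0(\cQ)$. Lemma~\ref{lem:koszul} shows
that $\Lambda^2_BQ$ is free of rank $1$ over $L'$. The surjections
$$
\Lambda^2_{L'}\fa^\ast\to\Lambda^2_{L'}Q\to\Lambda^2_BQ
$$
are therefore isomorphisms. The wedge product on $\fa^\ast$ is a perfect pairing
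and factors through $Q$, so $Q=\fa^\ast$.

If $h\in B$, then $hq\wedge q=0$ in $\Lambda^2_{L'}Q$ for all $q\in Q$. Applying
this to two basis vectors and their sum, we see that $h$ acts on $Q$ as a
scalar. The resulting homomorphism $B\to L'$ is a point $y\in Y(L')$. The map
$R\to\fa^\ast$ factors through the fiber of $\cF$ at $y$, which means that
$\fa\subseteq\ft_y$.

If also $\fa\subseteq\ft_{y'}$, there is a map $\cQ\to y'_\ast\fa^\ast$ that is
the identity on global sections. So $B$ acts on $Q$ through $y'$, and $y'=y$.
\end{proof}

For the rest of this section we work over $L$.

\begin{proposition}
\label{prop:exact}
Suppose that $y\in Y(L)$ and that $\vartheta_1,\dots,\vartheta_\nu$ is a basis
of a complement $\fa$ of $\fl_y$ in $\ft_y$.
\begin{enumerate}
\item If $\nu=1$, the centralizer of $\vartheta_1$ in $\n$ is $\fl_y$.
\item Suppose that $\nu=2$ and $d\ge 2$. If $u_1,u_2\in\p^{-d}$ satisfy
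$[\vartheta_1,u_2]=[\vartheta_2,u_1]$, then there is $u\in\p^{1-d}$ such that
$u_i=[\vartheta_i,u]$ for $i=1,2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:koszul}, the part of $\cK(Z)$ of any total degree $>\nu$ is
exact in positive degrees. It is a bounded complex of locally free sheaves, so
the same is true of its fiber at $y$. The fiber of $\cK(Z)$ is
$C^\bullet(\ft_y,Z)$. Thus $H^1(\ft_y,Z)$ vanishes in total degrees $>\nu$.

Choose a closed graded complement $\fc$ of $\fl_y$ in $\n$. It is an ideal of
$\fe$, as it contains everything of degree $\le -2$. Multiplication identifies
$\exp\fl_y\times\exp\fc$ with $\exp\fe/\exp\fa$. Here $\fl_y$ acts by
translation on the first factor and $\fa$ acts by conjugation on the second.
Hence
$$
H^1(\ft_y,Z)\cong H^1(\fa,\Sym\fc^\ast),
$$
and this has $H^1(\fa,\fc^\ast)$ as a direct summand. Dualize the vanishing of
this summand in total degree $d+1$. When $\nu=1$, it says that $\ad\vartheta_1$
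is injective on $\fc^{-d}$ for all $d\ge 1$. When $\nu=2$, it is the second
assertion.
\end{proof}

\subsection{Elements of degree zero}

\begin{lemma}
\label{lem:zero}
Every non-zero $f\in\p^0$ acts injectively on $\fe^{-1}$.
\end{lemma}

\begin{proof}
The group $\exp(Lf)$ acts on $Y$ over $X$. Locally over $X$, the torsor $Y$ is
trivial and has a function $h$ with $fh=1$. On the direct image of an
equivariant quasi-coherent sheaf, $f$ acts as a locally nilpotent $\cO_X$-linear
operator with $fh-hf=1$. It is surjective, since
$$
m=f\sum_{i\ge 0}\frac{(-1)^i}{(i+1)!}\,h^{i+1}f^im.
$$
So $f$ acts surjectively on $H^1$ of every equivariant sheaf, and on $H^0$ of
every vertical one.

Suppose that $f$ kills a non-zero $\vartheta\in\fe^{-1}$, and take
$\fa=L\vartheta$. Then $fR\subseteq M$, so the complex $M\otimes\cO_Y\to\cF$ is
equivariant. Its first hypercohomology group is $R/M$. This group is an
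extension of $H^0(\cQ)$ by $H^1$ of the kernel sheaf, so $f$ acts surjectively
on it. But $R/M$ is a line on which $f$ acts as zero.
\end{proof}

\begin{corollary}
\label{cor:higgs}
\begin{enumerate}
\item Suppose that $\nu=1$. If $\vartheta\in\theta_1+\p^{-1}$ commutes with a
non-zero $u\in\p^{-d}$, then $d=1$ and the image of $u$ in $\p_1^{-1}$ is
non-zero.
\item Suppose that $\nu=2$. If elements $u_\partial\in\Gr_F\p$ satisfy
\begin{equation}
\label{eqn:commute}
\theta_\partial u_{\partial'}-\theta_{\partial'}u_\partial
+[u_\partial,u_{\partial'}]=0
\qquad\text{for all }\partial,\partial'\in\Delta,
\end{equation}
then their components $u_\partial^0$ of degree $0$ vanish.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), Lemma~\ref{lem:zero} excludes $d=0$. Let $\fa$ be the span of
$\vartheta$ and $u$. If $d=1$, Proposition~\ref{prop:planes} shows that $u$
spans some $\fl_y$, which injects into $\p_1^{-1}$. Suppose that $d\ge 2$. By
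Lemma~\ref{lem:koszul}, $\cH^2\neq 0$ and hence $\cQ\neq 0$. By
Lemma~\ref{lem:vertical}, $H^0(\cQ)$ has dimension $1$. So $\cQ$ is the residue
field of a point $y\in Y(L)$, and $\vartheta\in\ft_y$. This contradicts
Proposition~\ref{prop:exact}(1).

In (2), the elements $u^0_{\partial_1}$ and $u^0_{\partial_2}$ of $F^0\p$
commute. By Lemma~\ref{lem:commute}, some non-trivial linear combination of
$\theta_1+u_{\partial_1}$ and $\theta_2+u_{\partial_2}$ has no component of
degree $0$. Its component $\vartheta\in\fe^{-1}$ is non-zero. The part of
(\ref{eqn:commute}) of degree $-1$ gives $[\vartheta,u_\partial^0]=0$ for all
$\partial$. Now apply Lemma~\ref{lem:zero}.
\end{proof}

\section{Flat Forms}

\subsection{Classification}

\begin{theorem}
\label{thm:flat}
For every differential curve of rank at least $2$:
\begin{enumerate}
\item the map $y\mapsto y^\ast\w$ is a bijection from $Y(L)$ to the set of flat
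forms with values in $F^{-1}\p$;
\item if $y\in Y(L)$ and $d\ge 1$, every $\nabla^y$-closed form with values in
$F^{-d}\p$ is exact.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\partial_1,\partial_2$ as in Section~\ref{sec:higgs}. Until the last
paragraph, we assume that $\Delta=\{\partial_1,\partial_2\}$.

We prove (1) over $L'=L$ and also over $L'=L[\epsilon]/(\epsilon^2)$, where
$\partial_i\epsilon=0$. Suppose that $\alpha=(\alpha_1,\alpha_2)$ is flat. Let
$\vartheta_i$ be the sum of $\theta_i$ and the class of $\alpha_i$ in $\p^{-1}$.
Flatness implies that $[\vartheta_1,\vartheta_2]=0$. By
Proposition~\ref{prop:planes}, there is a unique $y\in Y(L')$ such that $\ft_y$
contains both $\vartheta_i$. No other point can satisfy $y^\ast\w=\alpha$.

Since $\w$ maps the tangent space of the fiber of $Y\to X$ onto $F^0\p$, there
are derivations $\eta_i:\cO_{Y,y}\to L'$ that extend $\partial_i$ and satisfy
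$\w(\eta_i)=\alpha_i$. It suffices to show that they annihilate the ideal $\fm$
of $y$. For then $\eta_i=\partial_i\circ y^\ast$, so that $\alpha=y^\ast\w$.

We compute with differential forms on $Y$, restricted to the derivations that
lie over $V$. Every $\rho\in R$ is a $1$-form $w_0+\lambda(\w)$, where
$w_0\in V^\ast$ and $\lambda\in(\p/F^0)^\ast$. By (\ref{eqn:mc}),
$$
d\rho=dw_0+(\nabla\lambda)\wedge\w-\tfrac12\lambda([\w,\w]).
$$
As $\alpha$ is flat, the same formula with $\alpha$ in place of $\w$ computes
$d(w_0+\lambda(\alpha))$. Therefore
$$
d\rho(\eta_1,\eta_2)=d\big(w_0+\lambda(\alpha)\big)(\partial_1,\partial_2).
$$
If $\rho$ vanishes at $y$, then $w_0+\lambda(\alpha)=0$, and so
$d\rho(\eta_1,\eta_2)=0$. Given $h\in\fm$ and $w\in V^\ast$,
Corollary~\ref{cor:jets} provides such a $\rho$ with
$\rho\equiv hw \bmod \fm^2\cF$. We obtain
$$
\eta_1(h)\,w(\partial_2)-\eta_2(h)\,w(\partial_1)=0.
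$$
Since $w$ is arbitrary, $\eta_1(h)=\eta_2(h)=0$. This proves (1).

If $\zeta$ is an $L$-linear tangent vector of $Y$ at $y\in Y(L)$, then
(\ref{eqn:mc}) and Cartan's formula give
\begin{equation}
\label{eqn:cartan}
(y+\epsilon\zeta)^\ast\w=y^\ast\w+\epsilon\,\nabla^y\big(\w(\zeta)\big).
\end{equation}
Suppose that $\alpha$ is $\nabla^y$-closed with values in $F^{-d}\p$. If
$d\ge 2$, Proposition~\ref{prop:exact}(2) allows us to subtract an exact form so
that the values lie in $F^{1-d}\p$. We may thus assume that $d=1$. The form
$y^\ast\w+\epsilon\alpha$ is flat. By (1), it comes from a point of the form
$y+\epsilon\zeta$. Equation (\ref{eqn:cartan}) shows that $\alpha$ is exact.

We also note that an element $u\in F^{-d}\p$ with $\nabla^yu=0$ is zero. Indeed,
Proposition~\ref{prop:exact}(1), applied to $\partial_1$, shows that
$u\in F^{-1}\p$ and that its class in $\p^{-1}$ lies in $\fl_y$. So
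$u=\w(\zeta)$ for some $\zeta$. Equation (\ref{eqn:cartan}) and the uniqueness
in (1) give $\zeta=0$.

Finally, let $\Delta$ be arbitrary. We have found a form $y^\ast\w$ in case (1),
and an exact form in case (2), that agrees with $\alpha$ on $\partial_1$ and
$\partial_2$. On any other $\partial$, the difference lies in $F^{-d}\p$ for
some $d$. By flatness or closedness, it is killed by $\nabla^y_{\partial_1}$ and
$\nabla^y_{\partial_2}$. So it vanishes.
\end{proof}

\subsection{Finite depth}

Because the preceding results hold over all differential fields, they have
uniform truncated versions.

\begin{proposition}
\label{prop:uniform}
For each $g\ge 2$ there is an increasing function $\beta$, with $\beta(r)\ge r$,
such that the following hold for every differential curve of genus $g$ whenever
$r\ge 1$ and $n\ge\beta(r)$. In {\rm (b)--(e)} the rank is assumed to be at
least $2$.
\begin{enumerate}
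\item[(a)] Suppose that $\partial\in\Delta$ has non-zero Kodaira--Spencer class,
that $a\in\p_n^{-1}$ and $u\in\p_n^{-d}$, and that $\theta_\partial u+[a,u]=0$.
If $u$ is non-zero in depth $r$, then $d=1$ and $u$ is non-zero in depth $1$.
\item[(b)] If $u_\partial\in\Gr_F\p_n$ satisfy (\ref{eqn:commute}), then the
$u_\partial^0$ vanish in depth $r$.
\item[(c)] Every flat form with values in $F^{-1}\p_n$ agrees in depth $r$ with
$y^\ast\w$ for some $y\in Y(L)$.
\item[(d)] If $y,y'\in Y(L)$ and $y^\ast\w=y'^\ast\w$ in depth $n$, then $y$ and
$y'$ have the same image in $X(L)$.
\item[(e)] If $y\in Y(L)$, every $\nabla^y$-closed form with values in
$F^{-r-1}\p_n$ is exact in depth $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $g$, $r$ and one of the assertions. If it holds for one $n$, it holds for
all larger $n$. Suppose that for each $n\ge r$ it has a counterexample, over
$(L_n,\Delta_n)$. Let $(L,\Delta)$ be their ultraproduct with respect to a
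non-principal ultrafilter. As $S$ is of finite type over $\C$, we obtain a
differential curve over $L$. It inherits the hypothesis on Kodaira--Spencer
classes.

For each fixed $m$, the objects $\p_m$, $F^\bullet$, $\nabla$, $\cY_m$ and
$\w \bmod W_{-m-1}$ are given by finitely many algebraic data over $S$. So the
truncations to depth $m$ of the counterexamples define objects over $L$ that
satisfy the same equations. They are compatible as $m$ varies. In (a) we have
$d\le r$, so we may assume that $d$ does not depend on $n$.

The inverse limit over $m$ satisfies the hypothesis of the corresponding part of
Corollary~\ref{cor:higgs} or Theorem~\ref{thm:flat}. The conclusion therefore
holds over $L$ in depth $r$. Since $Y(L_n)\to Y_r(L_n)$ is surjective,
\L o\'s's theorem shows that it holds over $L_n$ for almost all $n$. This is a
contradiction.
\end{proof}

\section{Hodge Theory of Monodromy Groups}
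\label{sec:monodromy}

Suppose that $C\to T$ is a family of curves of genus $g$ over a smooth connected
complex variety, and set $\G=\pi_1^\tp(T,t)$. In this section we assume that the
family is pulled back along a morphism $T\to S$, and that the Zariski closure of
$\G$ in $\Sp(H)$ is connected. Both conditions can be arranged by replacing $T$
with a connected \'etale $T$-scheme. This replaces the image of the monodromy by
a subgroup of finite index. From now on, $\p$ and $\cP$ denote the complex
fibers over $t$.

\subsection{Algebraic cocycles}

Let $\cGhat$ be the tannakian group at $t$ of the category of variations over
$T$, and let $\cG$ be the Zariski closure of the image of $\G$ in it. Deligne's
bigrading $\bigoplus I^{p,q}$ of the fibers defines two cocharacters of
$\cGhat_\C$. The Hodge cocharacter $\mu$ gives the grading by $p$, which we call
the {\em degree}. It splits $F^\bullet$. The weight cocharacter gives the
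grading by $p+q$.

We use two results of D'Addezio and Esnault \cite[Thm.~1.1, Cor.~1.2]{de}. The
first is that $\cG$ is normal in $\cGhat$, and that the representations of
$\cGhat/\cG$ are the constant variations (cf.\ \cite{andre}). The second is that
the representations of $\cG$ are closed under extensions in the category of
$\Q$-local systems.

\begin{lemma}
\label{lem:mhs}
The representations of $\cG_\C$ are closed under extensions of complex local
systems. If $\UU$ is a variation with fiber $U$ and $q\le 2$, then
$H^q(\cG,U)\to H^q(T,\UU)$ is an injective morphism of MHS.
\end{lemma}

\begin{proof}
Closure under extensions means that $H^1(\cG,U)=H^1(T,\UU)$ for all
$\cG$-modules $U$. Both sides commute with direct limits, so this also holds for
infinite dimensional modules, and in particular for complex ones. Every
variation embeds in a direct limit of variations that is $\cG$-acyclic, namely
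the one with fiber $U\otimes\cO(\cGhat)$. Connecting homomorphisms in the
cohomology of $T$ are morphisms of MHS \cite{saito}. The second assertion now
follows by dimension shifting.
\end{proof}

A cocycle $\G\to\cP_n(\C)$ defines a homomorphism
$\G\to\cP_n\rtimes\Aut\cP_n$. The target acts faithfully on $W_n\cO(\cP_n)$, and
the action of $\G$ on the weight graded quotients does not depend on the
cocycle. By Lemma~\ref{lem:mhs}, the cocycle extends to an algebraic cocycle on
$\cG_\C$. It factors through the largest quotient of $\cG$ that is a
prounipotent extension of the image of $\cG$ in $\Sp(H)$. The kernel of this
quotient is normal in $\cGhat$. So the cocycle factors through the algebraic
monodromy group $G\subseteq\GL(\E_{t,\C})$ of a variation $\E$ such that
\begin{equation}
\label{eqn:E}
\p_n \text{ is a direct summand of } \E,
\text{ and } \ker\{G\to\Sp(H)\} \text{ is unipotent.}
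\end{equation}

Fix any $\E$ that satisfies (\ref{eqn:E}). The Lie algebra $\g$ of $G$ is stable
under $\cGhat$, so it is a sub-MHS of $\End\E_t$. The group $G$ is connected,
and its reductive quotient is semisimple \cite[4.2.9]{deligne:hodge}. It follows
that a finite dimensional $\g$-module is a $G$-module as soon as it has a
filtration whose graded quotients are. In particular, Lie algebra cocycles on
$\g$ with values in $\p_n$, or in a $G$-module, integrate uniquely to $G$.

\subsection{A normal form}

Let $L$ be an algebraic closure of $\C(T)$, and let $\Delta$ consist of the
partial derivatives with respect to a transcendence basis. The generic fiber of
$C\to T$ is a differential curve whose rank is the number of moduli.

\begin{lemma}
\label{lem:normal}
There is a flat form $\gamma$ with values in $F^{-1}\g\otimes L$ with the
following properties.
\begin{enumerate}
\item For each $G$-module $U$, the regular connection on $T$ with monodromy $U$
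becomes isomorphic over $L$ to $(U\otimes L,d+\gamma)$, naturally in $U$ and
compatibly with tensor products. The Hodge filtration of $\E$ corresponds to
$F^\bullet\E_t\otimes L$.
\item If $c:\g\to U$ is a cocycle and $c(\gamma)$ is exact for $d+\gamma$, then
$c$ is a coboundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Ghat$ be the identity component of the image of $\cGhat_\C$ in
$\GL(\E_{t,\C})$. By parallel transport, each point $t'$ of the universal
covering of $T$ has a Hodge cocharacter $\mu_{t'}:\Gm\to\Ghat$. These vary
continuously, so they are all conjugate in $\Ghat$. Their image in $\Ghat/G$ is
constant. The centralizer of $\mu$ maps onto the centralizer of this image, so
each $\mu_{t'}$ is conjugate to $\mu$ under $G$.

Consider the algebraic $G$-torsor with regular connection associated to
$\G\to G$. Its points are frames of $\E$. The frames that respect Hodge
filtrations form a closed subvariety, and we have just shown that it maps onto
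$T$. It therefore has a point over $L$. Let $\gamma$ be the connection form in
this frame. It lies in $F^{-1}\g\otimes L$ by Griffiths transversality. This
proves (1).

A horizontal element of $U\otimes L$ is a flat section over an \'etale
$T$-scheme. It is invariant under a subgroup of finite index of $\G$, and so
belongs to $U^G$. Now let $U\oplus\C e$ be the extension defined by $c$. If
$c(\gamma)=(d+\gamma)u$, then $e-u$ is horizontal. So the extension splits.
\end{proof}

We use this frame to identify the de Rham realization of $\p_n$ over $L$ with
$\p_n\otimes L$, and we use $\mu$ to identify it with its associated graded.
Then $\nabla=d+\gamma$. The components $\gamma_\partial^{-1}$ of degree $-1$
commute with each other, since $\gamma$ is flat, and $\gamma_\partial^{-1}$ acts
as $\theta_\partial$. The torsor defined by a cocycle $c:\g\to\p_n$ has
connection $\nabla+c(\gamma)$.

\section{Sections over Complex Varieties}

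In this section $C\to T$ is any family of curves of genus $g\ge 2$ over a smooth
connected complex variety. Each of the three statements below may be proved after
an \'etale base change. We will therefore use the assumptions and notation of
Section~\ref{sec:monodromy} in their proofs.

\subsection{Invariant conjugacy classes}

\begin{proposition}
\label{prop:fixed}
Suppose that the family is not isotrivial and that $n\ge\beta(r)$. If the
conjugacy class of an element of $\cP_n(\C)$ is fixed by the outer action of a
subgroup of finite index of $\G$, then the element is trivial in $\cP_r$.
\end{proposition}

\begin{proof}
Take $\E=\p_n$ and let $u$ be the logarithm of the element. Its adjoint orbit is
closed, as $\cP_n$ is unipotent. So the orbit is stable under $G$, and
$\g u\subseteq[\p_n,u]$. Suppose that $u$ is non-zero in $\p_r$. Order bidegrees
first by weight and then by degree, and let $v$ be the highest bihomogeneous
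component of $u$. It is non-zero in $\p_r$.

We claim that $\g v\subseteq[\p_n,v]$. Suppose that $\xi\in\g$ is bihomogeneous
and that $\xi v\neq 0$. Write $\xi u=[a,u]$, where the highest component $a'$ of
$a$ is as low as possible. If $a'$ is higher than $\xi$, then $[a',v]=0$. The
weight of this bracket is at least that of $\xi v$, hence at least $-n$. So it
also vanishes in $\Gr^W_\bullet\p$, and $a'=\lambda v$ for a scalar $\lambda$ by
Lemma~\ref{lem:commute}. Replacing $a$ by $a-\lambda u$ contradicts the choice
of $a$. Thus $a'$ is not higher than $\xi$, and $\xi v=[a',v]$. This proves the
claim.

The inclusion $\g v\subseteq[\p_n,v]$ can be read in the weight graded
quotients. There complex conjugation acts, and it exchanges the types $(p,q)$ and
$(q,p)$. After replacing $v$ by its conjugate if necessary, we may assume that
$v$ does not have type $(-1,0)$.

Choose $\partial$ with non-zero Kodaira--Spencer class. By the claim, there is
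$a\in\p_n^{-1}\otimes L$ with $\theta_\partial v+[a,v]=0$.
Proposition~\ref{prop:uniform}(a) shows that $v$ has degree $-1$ and weight
$-1$. So it has type $(-1,0)$, which is a contradiction.
\end{proof}

\subsection{Separation of points}

\begin{proposition}
\label{prop:separate}
If the family has at least two moduli, then distinct elements of $C(T)$ have
distinct classes in depth $\beta(1)$.
\end{proposition}

\begin{proof}
Set $n=\beta(1)$ and suppose that $b$ and $x$ have the same class. Use $b$ as
the basepoint, and let $P$ be the path torsor $\cP_{b,x}$ in depth $n$. Take
$\E=\p_n\oplus W_n\cO(P)$. The fixed locus of $G$ in $P$ is closed and
non-empty, and it is stable under $\mu$. The ring $\cO(P)$ has no elements of
negative degree. Taking a limit under $\mu$, we obtain a $G$-fixed point at
which $F^1\cO(P)$ vanishes.

By Lemma~\ref{lem:normal}, this point defines a horizontal point of $Y_n(L)$
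over $x$. If $y\in Y(L)$ lifts it, then $y^\ast\w=0$ in depth $n$. The same
holds for the constant path at $b$. So $x=b$ by
Proposition~\ref{prop:uniform}(d).
\end{proof}

\subsection{Construction of a point}

Denote the $i$th iterate of $\beta$ by $\beta^i$.

\begin{proposition}
\label{prop:point}
Suppose that the family has at least two moduli and that $s$ is a section of
depth $\beta^{r+2}(r)$. Then there are a connected \'etale $T$-scheme $T'$ and a
point $x\in C(T')$ such that $s$ and $s_x$ have the same class over
$\pi_1^\tp(T')$ in depth $r$.
\end{proposition}

\begin{proof}
Set $n_i=\beta^i(r)$. Choose $\E$ as in (\ref{eqn:E}) so that $s$ is given by an
algebraic cocycle on $G$. Its derivative is a linear map $c:\g\to\p_{n_{r+2}}$
that satisfies
\begin{equation}
\label{eqn:cocycle}
c([\xi,\xi'])=\xi c(\xi')-\xi'c(\xi)+[c(\xi),c(\xi')].
\end{equation}
Write $c=\sum_jc_j$, where $c_j$ raises degrees by $j$.

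\smallskip
{\em Step 1: if $j>0$, then $c_j$ vanishes in depth $n_{r+1}$.}
The $\gamma_\partial^{-1}$ commute, so the elements
$u_\partial=c(\gamma_\partial^{-1})$ satisfy (\ref{eqn:commute}). By
Proposition~\ref{prop:uniform}(b), $c_1(\gamma_\partial^{-1})$ vanishes in depth
$n_{r+1}$. Since $\gamma$ has degrees $\ge -1$ and $\p$ has degrees $\le 0$, it
follows that $c_j(\gamma)=0$ in this depth for all $j>0$.

Suppose that $i\le n_{r+1}$ and that all $c_j$ with $j>0$ vanish in depth $i-1$.
In depth $i$ they take values in the central subspace $\Gr^W_{-i}\p$. By
(\ref{eqn:cocycle}), they are linear cocycles. By Lemma~\ref{lem:normal}(2),
$c_j$ is the coboundary of an element, which we may take to have degree $j$.
There are no non-zero elements of positive degree, so $c_j=0$ in depth $i$. The
assertion follows by induction.

\smallskip
{\em Step 2: the component of degree zero comes from a point.}
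In depth $n_{r+1}$, the map $c_0$ now satisfies (\ref{eqn:cocycle}). So
$c_0(\gamma)$ is a flat form with values in $F^{-1}\p_{n_{r+1}}$. By
Proposition~\ref{prop:uniform}(c), there is $y\in Y(L)$ such that
$c_0(\gamma)=y^\ast\w$ in depth $n_r$.

\smallskip
{\em Step 3: in depth $r$, the section $c$ is conjugate to $c_0$.}
For $n\le n_r$, let $\g$ act on $\p_n$ through $\xi\mapsto\xi+\ad c_0(\xi)$. The
connection of this twisted module is $\nabla^y$. Suppose that $j\ge 1$ and that
$c_{-1},\dots,c_{1-j}$ vanish in depth $n$. Then $c_{-j}$ is a linear cocycle
for the twisted action. If it is a coboundary, it is the coboundary of an
element $u$ of degree $-j$. Conjugation by $\exp u$ then removes $c_{-j}$ and
leaves the components of higher degree unchanged.

We do this for $j=1,\dots,r$ in turn. At stage $j$ we begin in depth
$n_{r-j+1}$. The form $c_{-j}(\gamma)$ is $\nabla^y$-closed and has values in
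$F^{-j-1}$. Since $j\le r\le n_{r-j}$, Proposition~\ref{prop:uniform}(e) shows
that it is exact in depth $n_{r-j}$. By Lemma~\ref{lem:normal}(2), $c_{-j}$ is a
coboundary in that depth. After stage $r$ we are in depth $r$.

For $j>r$ there is no further loss of depth. If $i\le r$, then $F^{-r}$ is all
of $\Gr^W_{-i}\p$, and hence all of $H^1(T,\Gr^W_{-i}\p)$. By
Lemma~\ref{lem:mhs}, $H^1(\g,\Gr^W_{-i}\p)$ vanishes in degree $-j$. The same
then holds for $H^1$ of the twisted module $\p_r$. So the finitely many
remaining components can be removed in turn.

\smallskip
Let $x\in X(L)$ be the image of $y$. We have shown that, in depth $r$, the
torsors with connection defined by $s$ and by $x$ are isomorphic over $L$. The
point and the isomorphism are defined over some connected \'etale $T$-scheme
$T'$. Over $T'$ the two torsors have the same monodromy.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:depth} and \ref{thm:top}}

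In the situation of Theorem~\ref{thm:main}, we may replace $k$ by its algebraic
closure in $K$. Write $K=k(T)$, where $T$ is smooth and geometrically connected.
Shrink $T$ so that $C$ extends to a family over $T$ whose Kodaira--Spencer map
has rank $\ge 2$ at every point.

Any family over a $\kbar$-variety descends to a countable algebraically closed
field, which can be embedded in $\C$. These changes of field do not affect
\'etale fundamental groups. Fix also an embedding of $\Ql$ in $\C$. An
$\ell$-adic section then restricts to a complex section of the topological
fundamental group, which is dense in the geometric \'etale fundamental group. In
this way Propositions~\ref{prop:fixed} and \ref{prop:separate} apply to
$\ell$-adic sections over $\kbar$.

\subsection{Ramification and descent}

A continuous section over $G_{K\kbar}$ might be ramified along infinitely many
divisors. After truncation, this does not happen.

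\begin{lemma}
\label{lem:unramified}
If $s$ is a section of depth $\beta(n)$ over $G_{K\kbar}$, then its truncation
to depth $n$ comes from a section over $\pi_1(T_\kbar)$.
\end{lemma}

\begin{proof}
Regard $s$ as a homomorphism from $G_{K\kbar}$ to the extension of
$\pi_1(T_\kbar)$ by $\cP_{\beta(n)}(\Ql)$. Let $D$ be a prime divisor of
$T_\kbar$. Its inertia group $I$ is mapped into $\cP_{\beta(n)}(\Ql)$. As
$\kbar$ contains all roots of unity, $I$ is central in the decomposition group.
So the conjugacy class of each element of $s(I)$ is fixed by the fundamental
group of the smooth locus of $D$. The family over $D$ is not isotrivial, since
its Kodaira--Spencer map has rank $\ge 1$. By Proposition~\ref{prop:fixed},
$s(I)$ is trivial in depth $n$. The result follows from purity of the branch
locus.
\end{proof}

In the next lemma, $\G_0\subseteq\G$ is either $G_{K\kbar}\subseteq G_K$ or the
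inclusion of topological fundamental groups induced by a finite Galois \'etale
covering of the base. The family has at least two moduli.

\begin{lemma}
\label{lem:descent}
Suppose that $s$ is a section of depth $\beta(r)$ over $\G$ whose restriction to
$\G_0$ is conjugate to $s_x$, where $x$ is a point defined over the
corresponding extension or covering. Then $x$ descends to the base, and $s$ is
conjugate to $s_x$ over $\G$ in depth $r$.
\end{lemma}

\begin{proof}
The class of the restriction of $s$ is invariant under $\G/\G_0$. By
Proposition~\ref{prop:separate}, so is $x$. After conjugating, we may assume
that $s=s_x$ on $\G_0$. For each $\sigma\in\G$, the element
$s(\sigma)^{-1}s_x(\sigma)$ of $\cP_{\beta(r)}$ centralizes $s(\G_0)$. It is
trivial in depth $r$ by Proposition~\ref{prop:fixed}.
\end{proof}

\subsection{Finite and infinite depth}

\begin{proof}[Proof of Theorem~\ref{thm:depth} and its topological version]
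By Proposition~\ref{prop:separate}, we may take $r_0(g)=\beta(1)$ in both
versions. The class of a point lifts to every depth. It remains to prove the
converse.

Set $m=\beta(r)$ and $N'(r)=\beta^{m+2}(m)$. Suppose that $s$ is a topological
section of depth $N'(r)$. By Proposition~\ref{prop:point}, its class in depth
$m$ is that of a point over some $T'$. We may take $T'$ to be a finite Galois
\'etale covering of a dense open subset $U$ of $T$. By Lemma~\ref{lem:descent},
the class of $s$ over $U$ in depth $r$ is that of a point of $C(U)=C(T)$. Since
$\pi_1^\tp(U)\to\pi_1^\tp(T)$ is surjective, this proves the topological
version.

Now set $N(g,r)=\beta(N'(\beta(r)))$, and suppose that $s$ is a section of this
depth over $G_K$. By Lemma~\ref{lem:unramified}, its restriction to $G_{K\kbar}$
gives a section of depth $N'(\beta(r))$ over $\pi_1(T_\kbar)$. By the
topological version, its class in depth $\beta(r)$ is that of a section $x$ of a
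complex model of the family. There are only finitely many such sections, so $x$
is defined over the countable algebraically closed field of definition. It thus
belongs to $C(K\kbar)$. The conjugating element can be taken over $\Ql$, and by
continuity it conjugates $s$ to $s_x$ on all of $G_{K\kbar}$. Now apply
Lemma~\ref{lem:descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and its topological version]
Injectivity has been proved. Suppose that $s$ is a section with kernel $\cP$. By
Theorem~\ref{thm:depth}, there is a single rational point $x$ such that $s$ is
conjugate to $s_x$ in every finite depth. By Proposition~\ref{prop:fixed}, all
conjugating elements in depth $\ge\beta(r)$ have the same image in $\cP_r$.
These images are compatible as $r$ varies. Their limit conjugates $s$ to $s_x$.
\end{proof}

\begin{corollary}
\label{cor:profinite}
Under the hypotheses of Theorem~\ref{thm:main}, $C(K)$ maps bijectively to the
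set of $\pi$-conjugacy classes of sections of $\pi_1(C)\to G_K$. The same holds
when $\pi$ is replaced by its maximal pro-$\ell$ quotient.
\end{corollary}

\begin{proof}
Injectivity follows from Theorem~\ref{thm:main}. For surjectivity we use
Tamagawa's argument \cite{tamagawa}. The open subgroups that contain the image
of a section $s$ correspond to geometrically connected \'etale coverings
$C'\to C$, each of which has a unipotent section. Each has at least two moduli,
because $H^1(C,T_C)\to H^1(C',T_{C'})$ is injective and respects
Kodaira--Spencer classes. So each $C'(K)$ is finite and non-empty. A point of
the inverse limit of these sets is a point of the universal covering that is
fixed by $s(G_K)$. Its image in $C(K)$ induces $s$.
\end{proof}

\subsection{Complete families}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm:top}]
Suppose that distinct points $x,x'\in C(T)$ have the same class in depth $1$.
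Restrict to a smooth projective curve $B\subset T$ over which they remain
distinct and the family is not isotrivial. The difference of their classes in
$H^1(B,H)$ is the Leray component of the class of the divisor $x-x'$ on the
surface $C_B$. As it vanishes, this divisor is numerically a multiple of a
fiber, so $(x-x')^2=0$. But $x\cdot x'\ge 0$, and both sections have negative
self-intersection \cite{arakelov}. This proves injectivity.

Now suppose that a class of depth $1$ lifts to depth $2$. We may replace $T$ by
a smooth projective variety that is generically finite and Galois over it.
Indeed, a point found there descends by injectivity, and restriction is
injective on $H^1$ with coefficients in $H$. So we may assume the hypotheses of
Section~\ref{sec:monodromy}, and work with algebraic cocycles on $\cG_\C$.

Since $T$ is projective, $H^q(T,\Gr^W_{-n}\p)$ is pure of weight $q-n$
\cite{zucker}. By Lemma~\ref{lem:mhs}, so is $H^q(\cG,\Gr^W_{-n}\p)$ when
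$q\le 2$. In particular, our class is represented by a cocycle that is fixed by
the weight cocharacter. The obstruction to lifting a fixed cocycle from depth
$n-1$ to depth $n$ is a class of weight $0$ in $H^2(\cG,\Gr^W_{-n}\p)$. It
vanishes by hypothesis when $n=2$, and by purity when $n\ge 3$. The lifts form
an affine space on which $\Gm$ acts algebraically, so one of them is again
fixed. By induction, the class lifts to a section with kernel $\cP$. We have
already shown that such a section comes from a point.
\end{proof}

\section{Curves with One Modulus}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Since $g\ge 3$, the boundary of $\M_g[3]$ in its Satake compactification has
codimension $\ge 2$. A general linear section of dimension $1$ over
$\overline\Q$ is thus a smooth complete curve in $\M_g[3]$. Let $T$ be a smooth
ample curve on its inverse image in $\M_{g,1}[3]$. The universal curve restricts
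to a family $C\to T$ with one modulus and a section $b$.

By the Lefschetz theorem \cite{smt}, the geometric fundamental group of $T$ maps
onto that of $\M_{g,1}[3]$. So its image in $\Sp(H)$ is Zariski dense, and the
class $\kappa\in H^1(T,H)$ of the divisor $(2g-2)b-K_{C/T}$ is non-zero
\cite[Prop.~12.1]{hain}.

Choose a finite extension $k$ of $\Q_p$, with $p\neq\ell$, over which $T$, $C$
and $b$ are defined and have good reduction. Let $\F$ be its residue field and
set $K=k(T)$. The action of $G_K$ on $\cP$ defined by $b$ factors through the
specialization map $G_K\to\pi_1(T_\F)$, which is surjective. The class $\kappa$
comes from $H^1(T_\F,H)$.

By \cite{deligne:weil}, Frobenius acts on $H^q(T_{\overline\F},\Gr^W_{-n}\p)$
with weight $q-n$. For $n\ge 2$ this weight is non-zero, except when $q=n=2$. In
that case the group itself vanishes, because $\Gr^W_{-2}\p$ has no
$\Sp(H)$-coinvariants. The Hochschild--Serre spectral sequence gives
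$$
H^2(\pi_1(T_\F),\Gr^W_{-n}\p)=0\qquad\text{for all } n\ge 2.
$$
Hence every multiple $\lambda\kappa$, where $\lambda\in\Ql$, lifts to a
continuous cocycle $\pi_1(T_\F)\to\cP(\Ql)$. These cocycles pull back to
uncountably many elements of $\Hnab^1(G_K,\cP)$, which are already distinct in
depth $1$. On the other hand, $C(K)$ is finite by the theorem of Manin and
Grauert.
\end{proof}

\end{document}
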